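\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,tikz-cd,enumitem}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
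\newcommand{\bZ}{\mathbf Z}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\wT}{\widetilde T}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\emph{#1.}\enspace}

\title{\textbf{LOGARITHMIC CONTACTS IN ALL GENERA: A COMPARISON WITH
ROOT STACKS OF SYMMETRIC POWERS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,D)$ be a smooth projective simple normal crossings pair. We prove
an exact logarithmic/orbifold correspondence for $(X,D)$ in every genus
$g\geq1$ and for all nonnegative contact orders. On the space of stable
maps to $X$, the logarithmic virtual cycle is, up to a factorial, the
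pushforward of a \emph{genus-zero} orbifold virtual class. The orbifold is
a root stack of a toroidal blowup of a symmetric power of $X$. The formula
involves no constant coefficient in the root order and no correction
terms. It also holds over every logarithmic modification of the evaluation
space. Thus each primary logarithmic invariant of nonzero degree, even one
whose insertion is not a product over the markings, is an explicit multiple
of a genus-zero orbifold invariant. The main step is a smoothing theorem for
the universal target. We express smoothability by finitely many monomial
relations and show that a violated relation would produce an infinite walk
in a finite tree.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Tangency conditions and the comparison problem}

Tangency to a divisor $D\subset X$ can be imposed with logarithmic
structures \cite{GS13,Chen,AC14} or with twisted stable maps
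\cite{AV02,AGV08} to a root stack of $X$ along $D$. The first theory is
suited to degeneration and to mirror constructions. The second is the
Gromov--Witten theory of a smooth proper orbifold, with its usual splitting
axioms and quantum product. The comparison problem asks for a description
of the first in terms of the second.

When $D$ is smooth, the two agree in genus zero for large root order
\cite{ACW}. In higher genus the orbifold invariant is a polynomial in the
root order, and its value at zero is the relative invariant \cite{TY20}.
Fan--Wu--You extend this description to negative contacts \cite{FWY}.
Their cycle is identified with a punctured logarithmic cycle by
Battistella--Nabijou--Ranganathan (BNR) in genus zero \cite{BNRneg}, and by
Wang in genus one \cite{Wang}.

When components of $D$ meet, the theories differ already in genus zero
\cite{NR,BNR}. BNR prove that they agree in genus zero after enough blowups
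of strata \cite[Theorem~X]{BNR}. They conjecture the same in higher genus
for the constant coefficient of the multiroot theory of Tseng--You
\cite{TY23}; see \cite[Conjecture~W]{BNR}. In arbitrary genus,
Maulik--Ranganathan reconstruct logarithmic cycles recursively from the
absolute cycles of all strata \cite{MR}, and Herr--Holmes--Spelier prove
gluing formulae within the logarithmic theory \cite{HHS}. These results do
not identify the logarithmic cycle with an orbifold cycle. We give such an
identification for all pairs and all positive genera.

\subsection{The positive-genus problem}

Wang's argument compares both theories with one \emph{main component} in a
universal space of curves with a line bundle and a section. It uses
Crumplin's description of the other orbifold components, which have the
expected dimension in genus one and are removed by taking the constant
coefficient \cite[Section~4]{Wang}. In higher genus there are components of
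excess dimension.

We change the orbifold so that its moduli space maps entirely into the main
component. Following Costello \cite{Costello}, present the source as a
degree-$d$ cover of a rational curve, and view a map from the cover to $X$
as a map from the rational curve to $[X^d/S_d]$. A blowup of $X$ refines
the position of one point of the source relative to $D$. A blowup of $X^d$
also compares the positions of different points in a fibre of the cover.
These comparisons detect the smoothing conditions around circuits of the
source, although the dual graph of the base is a tree.

\subsection{Main results}

\paragraph{Numerical data.}
Let $X$ be a smooth projective complex variety and $D=D_1+\cdots+D_k$ a
simple normal crossings divisor with smooth components. Fix $g\geq1$,
$n\geq1$, a curve class $\beta\in H_2(X,\bQ)$, and markings
$x_0,x_1,\ldots,x_n$ with contact vectors
\[
 \mu_0=0,\qquad \mu_i=(\mu_{ij})_j\in\bZ_{\geq0}^k,\qquad
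 \sum_i\mu_{ij}=D_j\cdot\beta .
\]
Write $\Gamma$ for these data. Any of the $\mu_i$ may vanish. The marking
$x_0$ is auxiliary.

Put $\cA=[\mathbf A^1/\bG_m]$ and $I=\{(i,j):i\geq1,\ \mu_{ij}=0\}$. Fix a
smooth projective subdivision $\Delta$ of $\bR_{\geq0}^I$, with Artin fan
$\cA_\Delta$. The divisors $D_j$ on the $i$th factor, for $(i,j)\in I$,
define the evaluation space and the common target
\[
 \Ev=\Bigl(\prod_{i=1}^n\bigcap_{\mu_{ij}>0}D_j\Bigr)
      \times_{\cA^I}\cA_\Delta,\qquad
 B_\Gamma=\Mbar_{g,1+n}(X,\beta)\times_{X^n}\Ev .
\]
Let $\Log_\Gamma(X\mid D)$ be the stack of basic stable logarithmic maps,
modified by the fine and saturated base change along
$\cA_\Delta\to\cA^I$. Let $\varrho$ be its map to $B_\Gamma$. The trivial
subdivision gives the usual theory. Other choices give the non-product
insertions that occur in the degeneration formula \cite{Ran22,MR}.

\paragraph{The orbifold target.}
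Set
\[
 d=g+n,\qquad b=3g+n-1,\qquad G=S_d,\qquad
 A=\{1,\ldots,d\}\times\{1,\ldots,k\}\supset I,
\]
and collect all contacts in the vector
$\bmu=(\mu_1,\ldots,\mu_n,0,\ldots,0)\in\bZ^A$. A subdivision $\Sigma$ of
$\bR_{\geq0}^A$ is \emph{admissible} if it is smooth, projective and
$G$-invariant, refines both the barycentric subdivision and the pullback of
$\Delta$, and has $\bmu$ on one of its rays. It defines a blowup $X_\Sigma$
of $X^d$. Let
\[
 Y_{\Sigma,N}(X)\longrightarrow[X_\Sigma/G]
\]
be obtained by taking an $N$th root of each boundary divisor, one for each
$G$-orbit of rays. This is a smooth proper Deligne--Mumford stack with
projective coarse space.

Let $M_{\Sigma,N}$ be the stack of genus-zero twisted stable maps to
$Y_{\Sigma,N}(X)$ specified in Definition~\ref{def:cover}. They have one
marking $y$ of contact $\bmu$, one marking $y_\infty$ whose monodromy is a
$d$-cycle, and $b$ markings whose monodromy is a transposition. In
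addition, $n$ sheets over $y$ are labelled. The associated degree-$d$ cover
has genus $g$, and stabilizing its map to $X$ gives
$\Pi:M_{\Sigma,N}\to B_\Gamma$.

\paragraph{The universal comparison.}
Replacing $X$ by $\cA^k$ gives a finite-type Artin stack $\fU$ under
$B_\Gamma$ and a proper morphism $\pi:\fP_{\Sigma,N}\to\fU$, both
constructed in Section~\ref{sec:setup}. The main component $Z\subset\fU$ is
the closure of the locus of smooth curves on which the $j$th section has
divisor $\sum_i\mu_{ij}x_i$.

\begin{theorem}[Comparison with the main component]\label{thm:universal}
There is an admissible subdivision $\Sigma_0$ with the following property.
For every admissible refinement $\Sigma$ of $\Sigma_0$ and every $N$ larger
than a bound depending on $\Sigma$, the image of $\pi$ is $Z$, and
\[
 \pi_*[\fP_{\Sigma,N}]^{\vir}=b!\,[Z].
\]
\end{theorem}

The condition on $\Sigma$ is that it refine a finite hyperplane
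arrangement, given in Definition~\ref{def:fine}. No divisibility is
required of $N$.

\paragraph{The geometric cycle comparison.}

\begin{theorem}[All-genus logarithmic/orbifold comparison]\label{thm:main}
For $\Sigma$ and $N$ as in Theorem~\ref{thm:universal},
\begin{equation}\label{eq:main}
 \varrho_*[\Log_\Gamma(X\mid D)]^{\vir}
 =\frac1{(3g+n-1)!}\,\Pi_*[M_{\Sigma,N}]^{\vir}
 \qquad\text{in }A_*(B_\Gamma)_\bQ .
\end{equation}
\end{theorem}

Classes $\gamma\in H^*(\Ev)$ and $\gamma_0\in H^*(X)$ induce classes
$\widetilde\gamma$ and $\widetilde\gamma_0$ on the sectors of $y$ and
$y_\infty$; see Section~\ref{sec:geometric}. Let $\mathbf 1_{(2)}$ be the
fundamental class of the sector of the remaining markings.

\begin{corollary}[Numerical comparison]\label{cor:numbers}
With the orbifold curve classes fixed by $\beta$ and
Definition~\ref{def:cover},
\[
 \int_{[\Log_\Gamma(X\mid D)]^{\vir}}\ev^*\gamma\cdot\ev_0^*\gamma_0
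 =\frac1{b!}\,
 \bigl\langle\widetilde\gamma,\widetilde\gamma_0,
 \underbrace{\mathbf 1_{(2)},\ldots,\mathbf 1_{(2)}}_{b}
 \bigr\rangle^{Y_{\Sigma,N}(X)}_{0,\beta}.
\]
\end{corollary}

If $\beta\neq0$, taking $\gamma_0$ ample removes $x_0$ by the divisor
equation. Hence every primary logarithmic invariant of nonzero degree is
read from the big quantum cohomology of an orbifold.

\begin{remark}[Scope of the comparison]
The identity \eqref{eq:main} may be capped with cotangent classes or with
any class from $\Mbar_{g,1+n}$. We do not claim that these pull back to the
cotangent classes of the genus-zero space. The theorem uses a different
orbifold from Conjecture~W and does not decide that conjecture. It also
does not treat negative contacts, so it does not contain the theorem of
\cite{Wang}.
\end{remark}

\subsection{Proof strategy}

The use of symmetric powers is Costello's \cite{Costello}. The idea of
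refining the target until orbifold maps become smoothable is due to BNR
\cite{BNR}, and the organization through a universal main component
follows \cite{ACW,AW,Wang}. The new ingredient is the smoothing argument of
Section~\ref{sec:smoothing}. It allows monodromy among the boundary
divisors, does not use the slope-sensitivity criterion of \cite{BNR}, and
controls only the \emph{image} of the orbifold space, which may itself be
reducible.

\begin{enumerate}[label=\textbf{Step \arabic*.},leftmargin=*]
\item \textbf{Extract rational sections.}
For large $N$, the root lines on the rational base provide rational
sections of the boundary line bundles on every component of the cover.
Their orders at the nodes are bounded independently of $\Sigma$ and $N$.

\item \textbf{Reduce smoothing to finitely many relations.}
The leading coefficients of these sections define monomial equations. A
solution with prescribed limits smooths the cover. Its existence is decided
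by a finite list of relations, from which we define $\Sigma_0$.

\item \textbf{Verify the relations on the tree.}
A relation assigns an integer to each half-edge of the base. On a fine
subdivision, a positive integer forces another one further along the tree.
So all the integers vanish, and the relation telescopes.

\item \textbf{Compute the degree and pass to $(X,D)$.}
The virtual class now pushes forward to a multiple of $[Z]$, found by
counting covers. Virtual pullback gives Theorem~\ref{thm:main}.
\end{enumerate}

\section{Moduli spaces and conventions}\label{sec:setup}

\subsection{Ground field and Chow theory}

All stacks are over $\bC$, and Chow groups are those of \cite{Kresch} with
rational coefficients. Marking gerbes of twisted curves are not trivialized,
and evaluations land in the rigidified inertia stack \cite{AGV08}. A
\emph{pair} is a line bundle with a section, equivalently a map to $\cA$.

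We use the following form of base change. Suppose given a Cartesian square
of finite-type stacks with affine stabilizers,
\[
\begin{tikzcd}
 F'\ar[r,"\phi'"]\ar[d,"p'"']&H'\ar[d,"p"]\\
 F\ar[r,"\phi"']&H,
\end{tikzcd}
\]
where $p$ is proper, $p$ and $\phi$ are of Deligne--Mumford type, $\phi$ has
a perfect relative obstruction theory, and $\phi'$ has its pullback. Then
\begin{equation}\label{eq:push-pull}
 p'_*\phi'^{\,!}=\phi^!p_* .
\end{equation}
The pushforward is constructed in \cite[Theorem~B.17]{BSS}, and the formula
is \cite[Theorem~B.0.1]{HHS}, extending \cite{Manolache}. Our curves of
positive genus always carry a marking, so their automorphism groups are
affine.

A \emph{contraction} of marked prestable curves is a map whose
stabilization, as a marked map, is an isomorphism of marked curves. Locally
it is the stabilization for some additional markings. It therefore extends
uniquely to every deformation of the source over a complete local ring.
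Pairs of degree zero on all contracted components descend uniquely along
it.

\subsection{The universal target and the logarithmic cycle}

Consider genus-$g$ prestable curves $(C,x_0,\ldots,x_n)$ with pairs
$(M_j,s_j)$ of degrees $D_j\cdot\beta$, such that $s_j(x_i)=0$ whenever
$\mu_{ij}>0$. The smooth curves with
$\operatorname{div}(s_j)=\sum_i\mu_{ij}x_i$ form a locally closed substack
$Z^\circ\simeq\mathcal M_{g,1+n}$. Fix a finite-type open $\fU^0$ that
contains $Z^\circ$ and the image of $B_\Gamma$. Evaluating $(M_j,s_j)$ at
$x_i$ for $(i,j)\in I$, put
\[
 \fU=\fU^0\times_{\cA^I}\cA_\Delta .
\]
The locus $Z^\circ$ lifts isomorphically to $\fU$. Its reduced closure $Z$
is integral of dimension $3g+n-2=b-1$.

The map $X\to\cA^k$ is smooth with relative tangent bundle $T_X(-\log D)$.
Hence $\phi:B_\Gamma\to\fU$ has a perfect relative obstruction theory, dual
to the derived pushforward of $f^*T_X(-\log D)$ along the universal curve.

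\begin{lemma}[The logarithmic cycle]\label{lem:log}
We have $\varrho_*[\Log_\Gamma(X\mid D)]^{\vir}=\phi^![Z]$.
\end{lemma}

\begin{proof}
Let $\mathfrak L\to\fU$ be the stack of basic logarithmic maps to $\cA^k$
with the given contacts, restricted to $\fU^0$ and modified by $\Delta$. It
is logarithmically smooth, $\Log_\Gamma(X\mid D)$ is its base change along
$\phi$, and the logarithmic virtual class is the virtual pullback of
$[\mathfrak L]$ \cite{AW}. Its dense open of trivial logarithmic structure
maps isomorphically to $Z^\circ$. By \eqref{eq:push-pull}, it remains to
see that $\mathfrak L\to\fU^0$ is proper of Deligne--Mumford type.

We use the projective realization of \cite[Section~5.3]{Wang}. Smoothly
locally on $\fU^0$, embed $C$ in a product of projective spaces in such a
way that each $M_j$ is the restriction of a line bundle $\mathcal L_j$. The
sections $s_j$ then embed $C$ in the fibre product of the bundles
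$\mathbf P(\cO\oplus\mathcal L_j)$, and the zero sections pull back to the
given pairs. So the unmodified stack of enhancements is locally a base
change of the forgetful map from stable logarithmic maps to stable maps,
for a projective simple normal crossings pair. That map is proper of
Deligne--Mumford type \cite{GS13,AC14}, as is the modification by $\Delta$.
\end{proof}

\subsection{Subdivisions and root stacks}

Admissible subdivisions are cofinal among all subdivisions, by equivariant
toric resolution \cite{AWang}. We identify a ray of $\Sigma$ with its
primitive generator $v=(v_\alpha)\in\bZ^A$, and write $(\cE_v,e_v)$ for its
pair on $\cA_\Sigma$. The rays whose sections vanish at a given point span
a cone of $\Sigma$. The pair indexed by $\alpha\in A$ on $\cA^A$ pulls back
to
\begin{equation}\label{eq:cox}
 (M_\alpha,s_\alpha)=\bigotimes_v(\cE_v,e_v)^{\otimes v_\alpha}.
\end{equation}
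For an integral piecewise linear function $\varphi$, put
$\cO(\varphi)=\bigotimes_v\cE_v^{\varphi(v)}$.

The coordinates have a fixed order on each cone of $\Sigma$. Hence two
distinct rays in a $G$-orbit $\rho$ never lie in one cone, and their
sections have no common zero. The pair
$(\cE_\rho,e_\rho)=\bigotimes_{v\in\rho}(\cE_v,e_v)$ descends to
$[\cA_\Sigma/G]$. Let $\cY$ be the stack of $N$th roots
$(L_\rho,\theta_\rho)$ of all these pairs. The representable morphism
\begin{equation}\label{eq:etale-target}
 \cY\longrightarrow BG\times\prod_\rho\cA
\end{equation}
defined by the roots is \'etale, because $\cA_\Sigma\to\prod_\rho\cA$ is an
open immersion on the chart of each cone. For a scheme $W\to\cA^k$, or a
family of such schemes, set
\[
 W_\Sigma=W^d\times_{\cA^A}\cA_\Sigma,\qquad
 Y_{\Sigma,N}(W)=[W^d/G]\times_{[\cA^A/G]}\cY .
\]
Write $\bmu=\omega v_0$ with $v_0$ a ray. Put $\omega_\rho=\omega$ if
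$v_0\in\rho$, and $\omega_\rho=0$ otherwise. We always take $N>\omega$.

\subsection{The genus-zero spaces}

\begin{definition}[Orbifold data]\label{def:cover}
A map \emph{of type $\Gamma$} is a representable map to $Y_{\Sigma,N}(W)$
from a balanced twisted curve $T$ of genus zero, with markings
$y,y_\infty,z_1,\ldots,z_b$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the monodromy of the $G$-torsor is trivial at $y$, a $d$-cycle at
$y_\infty$, and a transposition at each $z_l$;
\item $L_\rho$ has degree $\omega_\rho/N$, age $\omega_\rho/N$ at $y$, and
age zero at all other markings.
\end{enumerate}
Let $C_T$ be the coarse space of the associated degree-$d$ cover. If
$\omega>0$, each point of the torsor over $y$ lies on the divisor of exactly
one ray $v$ in the orbit of $v_0$, and the $d$ blocks of $\omega v$ assign
a contact vector to each sheet. If $\omega=0$, assign zero to every sheet.
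The data include a choice of distinct sheets $x_1,\ldots,x_n$ over $y$ with
vectors $\mu_1,\ldots,\mu_n$. The point of $C_T$ over $y_\infty$ is $x_0$.
\end{definition}

The $d$-cycle makes $C_T$ connected. Its genus is $g$, since
$-2d+(d-1)+b=2g-2$. The map to $[W^d/G]$ is equivalent to the torsor
together with a map $C_T\to W$. Ordering the sheets over $y$ with
$x_1,\ldots,x_n$ first gives a point of $\cA_\Sigma$. Its image in
$\cA_\Delta$ does not depend on the order of the other sheets.

Let $M_{\Sigma,N}$ parametrize the stable maps of type $\Gamma$ to
$Y_{\Sigma,N}(X)$ for which $C_T\to X$ has class $\beta$. It is finite
\'etale over an open and closed substack of the stack of twisted stable
maps, whose virtual class it inherits. If $\mu_{ij}>0$, then
\eqref{eq:cox} shows that $x_i$ maps to $D_j$. This defines $\Pi$.

Let $\fP_{\Sigma,N}$ parametrize an object $C$ of $\fU^0$ together with a
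stable map of type $\Gamma$ to $Y_{\Sigma,N}(C)$ for which $C_T\to C$ is a
contraction. Evaluation at $y$ defines $\pi:\fP_{\Sigma,N}\to\fU$.

\begin{lemma}[The universal orbifold space]\label{lem:P}
The morphism $\pi$ is proper of Deligne--Mumford type. The stack
$\fP_{\Sigma,N}$ carries a virtual class of dimension $b-1$. It is
unobstructed, hence smooth of dimension $b-1$, wherever $T$ is smooth.
\end{lemma}

\begin{proof}
Smoothly locally on $\fU^0$, the stack $Y_{\Sigma,N}(C)$ is proper and
Deligne--Mumford with projective coarse space. An ample class is a
combination of the $\cE_\rho$ and a class pulled back from $\Sym^dC$, so
its degree on $T$ is fixed. Twisted stable maps of this degree form a
proper Deligne--Mumford stack \cite{AV02}. The conditions of
Definition~\ref{def:cover} are open and closed, and the labelling is finite
\'etale. The contraction condition is a base change of the section of the
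stack of stable maps to $C$ given by the identity. That section is proper,
since the stack is separated. Finally $\fU\to\fU^0$ is representable and
separated, so $\pi$ has the stated properties.

Let $\mathfrak B$ be the smooth stack of twisted curves with a $G$-torsor
and line bundles $L_\rho$, and let $\mathfrak S\to\mathfrak B$ add the
sections $\theta_\rho$. The map $\fP_{\Sigma,N}\to\mathfrak S$ is \'etale.
Indeed, the lift along \eqref{eq:etale-target}, the labelling, the
contraction, and the descent of the pairs to $C$ all extend uniquely to
infinitesimal deformations. The equations $s_j(x_i)=0$ for $\mu_{ij}>0$ hold
automatically, because a section vanishes on a gerbe where its line has
nonzero age. The remaining conditions are open.

We use the obstruction theory for sections over $\mathfrak B$, dual to
$\bigoplus_\rho\mathbf R\Gamma(T,L_\rho)$. Each $L_\rho$ has Euler
characteristic one and contributes $-1$ to $\dim\mathfrak B$. The virtual
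dimension is therefore $(b+2)-3$. If $T$ is smooth, the pushforward of
$L_\rho$ to the coarse curve is $\cO_{\mathbf P^1}$, so there are no
obstructions.
\end{proof}

\begin{example}[Constant maps of genus one]
Take $D$ smooth, $g=n=1$, and $\beta=0$. For the barycentric subdivision,
$X_\Sigma$ is the blowup of $X^2$ along $D^2$. The involution fixes the
strict transform of the diagonal and a second copy of $D$. It acts
nontrivially on the exceptional line bundle along the latter, which is
therefore excluded by Definition~\ref{def:cover}(ii). The strict transform
of the diagonal has normal bundle $T_X(-\log D)$. The orbifold obstruction
space is thus $H^1(C_T,\cO)\otimes T_X(-\log D)$, as in the logarithmic
theory. The root lines live on a rational curve, so no Jacobian factor
appears.
\end{example}

\section{Rational sections and bounded slopes}\label{sec:slopes}

In this section and the next, fix a $\bC$-point of $\fP_{\Sigma,N}$. Let
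$\wT$ be the coarse space of its $G$-torsor. This is a nodal curve,
possibly disconnected, with an equivariant map to the scheme $C_\Sigma$.
We have $C_T=(\wT\times\{1,\ldots,d\})/G$, and $(M_j,s_j)$ pulls back to
$(M_{(a,j)},s_{(a,j)})$ on $\wT\times\{a\}$.

\subsection{Sections at large root order}

\begin{lemma}[Degree bound]\label{lem:degree}
Let $\Sigma'$ be an invariant projective subdivision and $\varphi$ an
invariant integral piecewise linear function on it. The degree of
$\cO(\varphi)$ on subcurves of $\wT$ is bounded in absolute value,
uniformly in the admissible refinement $\Sigma$ of $\Sigma'$, in $N$, and
in the point of $\fP_{\Sigma,N}$.
\end{lemma}

\begin{proof}
Work on a finite-type atlas of $\fU^0$ with a relatively ample line bundle
$H$ on $C$. There is a relatively ample bundle
$\mathcal H=(H^{\boxtimes d})^{\otimes l}\otimes\cO(\varphi')$ on
$C_{\Sigma'}$ with $\varphi'$ invariant. Its degree on $\wT$ is
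$|G|(l\deg H+\varphi'(\bmu))$, by Definition~\ref{def:cover}(ii) and the
contraction condition. A fixed power of $\mathcal H$ remains relatively
nef after tensoring with $\cO(\pm\varphi)$, which gives the bound.
\end{proof}

The first step of the next proof is the genus-zero degree argument of
\cite{ACW}.

\begin{lemma}[Rational sections]\label{lem:sections}
Suppose that $N$ is large in terms of $\Sigma$. There is a $G$-equivariant
system of nonzero rational sections $\sigma_{u,v}$ of $\cE_v|_u$, indexed
by components $u$ of $\wT$ and rays $v$, with these properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $e_v|_u\neq0$, then $\sigma_{u,v}=e_v|_u$.
\item Zeros and poles occur only at nodes and over $y$. The orders on the
two branches of a node are opposite.
\item At a point over $y$ with contact vector $\omega v'$, the order of
$\sigma_{u,v}$ is $\omega$ for $v=v'$ and zero otherwise.
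\end{enumerate}
\end{lemma}

\begin{proof}
\proofstep{Step 1: the base curve}
Fix $\rho$. A branch $h$ of a node of $T$ lies on one of the two subcurves
obtained by cutting that node. Let $\nu_h$ be the degree of $L_\rho$ on
this subcurve, minus $\omega_\rho/N$ if it contains $y$. Opposite branches
have opposite $\nu_h$. Since the nodes are balanced, $\nu_h$ is congruent
modulo $\bZ$ to the age of $L_\rho$ at $h$.

On each component of $T$, consider the divisor with coefficient $\nu_h$ at
each branch and $\omega_\rho/N$ at $y$, if present. It has the same degree
and ages as $L_\rho$. The component is rational, so this is the divisor of
a rational section $\zeta_\rho$ of $L_\rho$.

By Lemma~\ref{lem:degree}, $N\nu_h$ is bounded independently of $N$. Take
$N$ so large that all $|\nu_h|<1$. Suppose that $\theta_\rho$ is nonzero on
a component. At each point its order is nonnegative and congruent modulo
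$\bZ$ to the order of $\zeta_\rho$, which is less than one. Thus
$\operatorname{div}\theta_\rho\geq\operatorname{div}\zeta_\rho$, and
equality holds by degree. On such components we scale so that
$\zeta_\rho=\theta_\rho$.

\proofstep{Step 2: the Galois cover}
Let $v\in\rho$. If $e_v|_u\neq0$, define $\sigma_{u,v}$ by (i). Otherwise
the other sections $e_{v'}$ with $v'\in\rho$ have no zeros on $u$, and we
set
\[
 \sigma_{u,v}=\zeta_\rho^N\Big/\prod_{v'\in\rho,\ v'\neq v}e_{v'} .
\]
These choices are equivariant. In both cases, the order of $\sigma_{u,v}$
is that of $\zeta_\rho^N$ at points where $e_v$ vanishes, and is zero
elsewhere. The map from $\wT$ to the coarse curve of $T$ is unramified over
$y$ and has equal ramification indices on the two branches of a node. This
proves (ii) and (iii).
\end{proof}

From now on $N$ is as in Lemma~\ref{lem:sections}. Define
\begin{equation}\label{eq:sigma}
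 \sigma_{u,\alpha}=\prod_v\sigma_{u,v}^{v_\alpha},\qquad
 R_u=\{v:e_v|_u=0\},\qquad p_u=\sum_{v\in R_u}v\in\bZ^A .
\end{equation}
By \eqref{eq:cox}, $\sigma_{u,\alpha}$ is a rational section of
$M_\alpha|_u$, and
\begin{equation}\label{eq:s-sigma}
 s_\alpha|_u=
 \begin{cases}
  \sigma_{u,\alpha},&(p_u)_\alpha=0,\\
  0,&(p_u)_\alpha>0.
 \end{cases}
\end{equation}
The \emph{slope} at a nodal branch $h$ on $u$ is
\[
 m_h=(\ord_h\sigma_{u,\alpha})_\alpha=\sum_v\ord_h(\sigma_{u,v})\,v .
\]

\subsection{The reduced tree}

Stabilize the coarse marked map $T\to\Sym^dC$, and let $\mathsf T$ be the
resulting dual tree. Call a component of $T$, or one above it,
\emph{essential} if it survives. The number of vertices of $\mathsf T$ is
bounded in terms of $b$ and the number of components of $C$. In particular
it is bounded independently of $\Sigma$ and $N$.

A maximal connected inessential subcurve of $T$ has at most two
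\emph{ends}, meaning markings or attaching nodes. The monodromy is trivial
at nodes off the path joining its ends, and the components on that path
have cyclic covers. Its preimage in $\wT$ is therefore a disjoint union of
rational trees, each having one point over each end. Each of these trees
maps to a point of $C^d$. Contracting them gives $\wT'$, and contractions
\[
 C_T\longrightarrow C'=(\wT'\times\{1,\ldots,d\})/G\longrightarrow C .
\]

All $M_\alpha$ are trivial on a contracted tree, so the orders of
$\sigma_{u,\alpha}$ sum to zero on each of its components. Hence the slope
is zero off the path joining the ends and constant along that path. If the
path leads to a point over a marking, the constant is the contact vector
there. Using equivariance, we obtain rational sections $\sigma_{w,j}$ of
$M_j$ on the components $w$ of $C'$. They have order $\mu_{ij}$ at $x_i$,
opposite orders on the branches of each node, and no other zeros or poles.

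\begin{lemma}[Uniform slope bound]\label{lem:slope}
The slopes $m_h$ lie in a finite set independent of $\Sigma$, of $N$, and
of the point of $\fP_{\Sigma,N}$.
\end{lemma}

\begin{proof}
Let $\varphi_r$ be the $r$th smallest coordinate on $\bR^A_{\geq0}$. It is
invariant, and linear on each cone of the barycentric subdivision. On the
cone of $\Sigma$ determined by a node, the functions $\varphi_r$ are the
coordinates in some order. Thus the orders at $h$ of the rational sections
$\prod_v\sigma_{u,v}^{\varphi_r(v)}$ of $\cO(\varph_r)$, as $r$ varies, are
the coordinates of $m_h$.

Cut $T$ at the node below $h$, and sum the divisors of these sections over
the preimage of the side containing $h$. Internal nodes cancel. The
remaining branches form the $G$-orbit of $h$ and have equal orders. The
points over $y$ contribute either $0$ or $|G|\varphi_r(\bmu)$. The total is
bounded by Lemma~\ref{lem:degree} for the barycentric subdivision, and the
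claim follows.
\end{proof}

\section{Smoothing on a sufficiently fine subdivision}\label{sec:smoothing}

\subsection{The leading-coefficient equations}

Put $\bT=\bG_m^A$. Choose a point $\widetilde y\in\wT$ over $y$ whose first
$n$ sheets are $x_1,\ldots,x_n$. Starting at its image in $\wT'$, lift the
tree $\mathsf T$ to the dual graph of $\wT'$. Each vertex $t$ now has an
essential component $u_t$, and each edge has a node of $\wT'$. Let $t_0$ be
the initial vertex and write $p_t=p_{u_t}$.

Let $\bT_t\subset\bT$ be the subtorus fixed by the stabilizer of $u_t$ in
$G$. Its points are families of scalars $c_{w,j}$, where $w$ runs over the
components of $C'$ above $t$. The vector $p_t$ is a cocharacter of $\bT_t$.

Trivialize the fibres of the $M_\alpha$ at each chosen node, and choose a
coordinate $\xi_h$ on each branch. The leading coefficients of the
$\sigma_{u_t,\alpha}$ at $h$ form an element $\lambda_h\in\bT$. Consider
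the following equations in unknowns $c_t\in\bT_t$ and $q_e\in\bG_m$:
\begin{equation}\label{eq:system}
 \lambda_h\,c_t\,q_e^{m_h}=\lambda_{h'}\,c_{t'}
 \qquad\text{for each edge $e=(h,h')$ from $t$ to $t'$.}
\end{equation}
Equations of this kind also appear in Farajzadeh Tehrani's analytic
description of logarithmic maps \cite{Tehrani}.

For $(i,j)\in I$, trivialize $M_j|_{x_i}$ by $\sigma_{w,j}(x_i)$. The chosen
lift to $\cA_\Delta$ becomes a point $\eta$ of the toric variety of
$\Delta$, in the orbit of some cone $\delta$. Fix in advance a finite
generating set of each monoid $\delta^\vee\cap\bZ^I$. We prescribe these
limits:
\begin{equation}\label{eq:limits}
\begin{aligned}
 q_e&\longrightarrow0,\\
 (c_t)_\alpha&\longrightarrow1\ \text{ if }(p_t)_\alpha=0,\qquad
 (c_t)_\alpha\longrightarrow0\ \text{ if }(p_t)_\alpha>0,\\
 \chi(c_{t_0})&\longrightarrow\chi(\eta)
 \quad\text{for the generators $\chi$ of $\delta^\vee\cap\bZ^I$.}
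\end{aligned}
\end{equation}

\begin{lemma}[Smoothing criterion]\label{lem:plumbing}
If \eqref{eq:system} has a solution over $\bC(\!(\tau)\!)$ with limits
\eqref{eq:limits} at $\tau=0$, then the image of our point in $\fU$ belongs
to $Z$.
\end{lemma}

\begin{proof}
Every node of $C'$ is the image of a chosen node $e$ of $\wT'$ on some sheet
$a$. Let $r$ be the ramification index of that sheet map at the node. Choose
branch coordinates $\xi,\xi'$ on $C'$ that pull back to $\xi_h^r$ and
$\xi_{h'}^r$ to leading order, and put $q=q_e^r$. The $(a,j)$-component of
\eqref{eq:system} reads
\begin{equation}\label{eq:node}
 \lambda\,c_{w,j}\,q^m=\lambda'\,c_{w',j},
\end{equation}
where $\lambda\xi^m$ and $\lambda'(\xi')^{-m}$ are the leading terms of
$\sigma_{w,j}$ and $\sigma_{w',j}$.

Smooth the marked curve $C'$ over $\bC[\![\tau]\!]$, with local equations
$\xi\xi'=q$. On the total space consider
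\[
 F_j=\sum_i\mu_{ij}x_i+\sum_w\ord_\tau(c_{w,j})\,w .
\]
This divisor is effective by \eqref{eq:limits}. It is Cartier, because
\eqref{eq:node} shows that $c_{w,j}\xi^m$ is a local equation at a node. Let
$\mathbf s$ be the canonical section of $\cO(F_j)$.

The restriction of $\mathbf s/c_{w,j}$ to $w$ has the same divisor as
$\sigma_{w,j}$. Matching these two rational sections identifies
$\cO(F_j)|_w$ with $M_j|_w$. In the local frame
$\mathbf e=\mathbf s/(c_{w,j}\xi^m)$ we have
\[
 \frac{\mathbf s}{c_{w,j}}=\xi^m\mathbf e,\qquad
 \frac{\mathbf s}{c_{w',j}}=\frac{\lambda'}{\lambda}(\xi')^{-m}\mathbf e .
\]
So the identifications agree at the nodes. By \eqref{eq:s-sigma} and
\eqref{eq:limits}, they carry $\mathbf s$ to $s_j$.

The generic fibre lies in $Z^\circ$. For $(i,j)\in I$ and $x_i\in w$, the
value of $\mathbf s$ at $x_i$ in the frame $\mathbf s/c_{w,j}$ is $c_{w,j}$.
The last line of \eqref{eq:limits} therefore says that the lift to
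$\cA_\Delta$ specializes to $\eta$. Finally, extend the contraction $C'\to C$
over $\bC[\![\tau]\!]$ and descend the pairs. The generic fibre is
unchanged, and the special fibre becomes the given point of $\fU$.
\end{proof}

\subsection{Monomial relations and the choice of subdivision}

A \emph{monomial} on a torus is a character multiplied by a nonzero
constant. Let $E_1,\ldots,E_r$ and $F_1,\ldots,F_s$ be monomials on a
complex torus $\mathbf S$, and let $f_1,\ldots,f_s\in\bC$. A
\emph{relation} is a pair $(\chi,\nu)\in\bZ^r\times\bZ^s$, with
$\nu_i\geq0$ whenever $f_i=0$, such that
\begin{equation}\label{eq:relation}
 \prod_iF_i^{\nu_i}=\kappa\prod_lE_l^{\chi_l}
 \quad\text{on }\mathbf S\text{ for some }\kappa\in\bC^\times .
\end{equation}
It is \emph{satisfied} if $\prod_if_i^{\nu_i}=\kappa$, where $0^0=1$. By
Gordan's lemma, the relations form a finitely generated monoid. This monoid
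depends only on the underlying characters and on the set $\{i:f_i=0\}$.

\begin{lemma}[Monomial criterion]\label{lem:monomial}
If a set of generating relations is satisfied, there is a point
$x(\tau)\in\mathbf S(\bC(\!(\tau)\!))$ with $E_l(x(\tau))=1$ and
$F_i(x(\tau))\to f_i$ for all $l$ and $i$.
\end{lemma}

\begin{proof}
All relations are then satisfied. Consider the monomial map formed by the
$E_l$ and the $F_i$ with $f_i\neq0$. Its image is a translated subtorus, cut
out by the characters that are constant on it. These give relations in which
$\nu_i=0$ whenever $f_i=0$. Hence there is a point $x_*\in\mathbf S$ where
all $E_l$ equal $1$ and these $F_i$ equal $f_i$.

Since $\kappa\neq0$, no relation has $\nu_i>0$ for an index with $f_i=0$.
Farkas' lemma therefore gives an integral cocharacter $\ell$ that is
orthogonal to the $E_l$ and to the $F_i$ with $f_i\neq0$, and is positive on
the other $F_i$. Take $x(\tau)=x_*\tau^\ell$.
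\end{proof}

Apply this to $\mathbf S=\prod_t\bT_t\times\prod_e\bG_m$. The $E_l$ are the
coordinates of $\lambda_hc_tq_e^{m_h}(\lambda_{h'}c_{t'})^{-1}$, and the
conditions $F_i\to f_i$ are \eqref{eq:limits}. The first entry of a
relation is now a family $(\chi_e)$ of characters of $\bT$, one for each
edge of $\mathsf T$.

The monoid of relations depends only on the following \emph{combinatorial
type}: the rooted tree $\mathsf T$, the subtori $\bT_t$, the slopes $m_h$,
the supports of the vectors $p_t$, and the cone $\delta$. The tree has
bounded size, and each $\bT_t$ is given by a partition of
$\{1,\ldots,d\}$. By Lemma~\ref{lem:slope}, all types that occur belong to
one finite list, independent of $\Sigma$ and $N$.

\begin{definition}[Fine subdivisions]\label{def:fine}
Choose generating relations for each type in this list. Let $\mathcal X$ be
the finite set consisting of their characters $\chi_e$, the chosen
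generators of all the monoids $\delta^\vee\cap\bZ^I$, and the negatives of
these. An admissible subdivision is \emph{fine} if each
$\chi\in\mathcal X$ is nonnegative or nonpositive on each of its cones.
\end{definition}

Fine subdivisions exist, and their admissible refinements are fine. We take
$\Sigma_0$ to be any one of them. For the rest of this section, $\Sigma$ is
fine.

\subsection{Contracted paths and the tree argument}

The number of inessential components depends on $\Sigma$. The next lemma
shows that the information we need passes through any number of them. For a
character $\chi$ of $\bT$, write
$\chi(\sigma_u)=\prod_\alpha\sigma_{u,\alpha}^{\chi_\alpha}$.

\begin{lemma}[Propagation along a path]\label{lem:path}
Let $u_0,\ldots,u_l$, with $l\geq1$, be the path of components of $\wT$
corresponding to an edge of $\mathsf T$, or the path between $u_{t_0}$ and
the component containing $\widetilde y$. Give it either orientation, and let
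$m$ be its constant slope. Let $\chi\in\mathcal X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\pair\chi m$ and $\pair\chi{p_{u_0}}$ are nonnegative and not both
zero, then $\pair\chi{p_{u_l}}>0$.
\item If both are zero, then $\pair\chi{p_{u_i}}=0$ for all $i$. The sections
$\chi(\sigma_{u_i})$ have matching nonzero values at the nodes of the path,
and are constant on its inessential components.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to cross one node, from $u$ to $u'$. Write $R=R_u$ and
$R'=R_{u'}$, and let $o_v$ be the order of $\sigma_{u,v}$ at the node. The
rays in $R\cup R'$ span a cone of $\Sigma$. Lemma~\ref{lem:sections} gives
\[
 m=\sum_vo_vv,\qquad o_v>0\ \text{ on }R'\setminus R,\qquad
 o_v<0\ \text{ on }R\setminus R' .
\]
For $v\notin R\cup R'$, the two orders are nonnegative and opposite. Thus
$o_v=0$, and $e_v$ does not vanish at the node.

Assume that $\pair\chi m\geq0$, $\pair\chi{p_u}\geq0$, and
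$\pair\chi{p_{u'}}\leq0$. If $\chi$ is nonnegative on the cone, it vanishes
on $R'$. The inequality $\pair\chi m\geq0$ then forces it to vanish on
$R\setminus R'$. If $\chi$ is nonpositive on the cone, it vanishes on $R$,
and the same inequality forces it to vanish on $R'\setminus R$. In either
case $\pair\chi m=\pair\chi{p_u}=0$. This proves (i).

In (ii), constancy of sign shows that $\chi$ vanishes on $R$, and
$\pair\chi m=0$ then shows that it vanishes on $R'$. Both $\chi(\sigma_u)$
and $\chi(\sigma_{u'})$ are therefore restrictions of
$\prod_{v\notin R\cup R'}e_v^{\pair\chi v}$, which is invertible at the
node. On an inessential component, $\chi(\sigma_u)$ is a rational section of
a trivial bundle. It has no zeros or poles, since the slopes off the path
vanish and $\pair\chi m=0$. So it is constant.
\end{proof}

\begin{proposition}[Smoothing theorem]\label{prop:smoothing}
If $\Sigma$ is fine and $N$ is large in terms of $\Sigma$, the image of
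$\pi$ is contained in $Z$.
\end{proposition}

\begin{proof}
It is enough to treat $\bC$-points. By Lemmas~\ref{lem:plumbing}
and~\ref{lem:monomial}, we must verify the generating relations chosen in
Definition~\ref{def:fine}.

\proofstep{Step 1: a curve with the prescribed limits}
We claim that
\begin{equation}\label{eq:test}
 c_t=\tau^{p_t},\qquad q_e=\tau
\end{equation}
has the limits \eqref{eq:limits}, although it need not solve
\eqref{eq:system}. Only the last line of \eqref{eq:limits} requires proof.

Let $\chi$ be a chosen generator of $\delta^\vee\cap\bZ^I$, and let $u$ be
the component containing $\widetilde y$. Then $\pair\chi\bmu=0$, and $\chi$
is nonnegative on the rays whose sections vanish at $\widetilde y$. These
rays are those of $R_u$, together with $v_0$ if $\omega>0$. Moreover,
$\chi(\eta)$ is the value of $\prod_ve_v^{\pair\chi v}$ at $\widetilde y$.

If $\pair\chi{p_u}>0$, then $\chi(\eta)=0$, and $\pair\chi{p_{t_0}}>0$ by
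Lemma~\ref{lem:path}(i). If $\pair\chi{p_u}=0$, then
$\chi(\eta)=\chi(\sigma_u)(\widetilde y)$. By Lemma~\ref{lem:path}(ii) and
our choice of trivialization, this value is $1$ and $\pair\chi{p_{t_0}}=0$.
When $u=u_{t_0}$, both conclusions are immediate. In every case
$\chi(\tau^{p_{t_0}})\to\chi(\eta)$.

\proofstep{Step 2: the inequalities of a relation}
Fix a generating relation $((\chi_e),\nu)$ with constant $\kappa$. For an
edge $e=(h,h')$ put $\chi_h=\chi_e$ and $\chi_{h'}=-\chi_e$. Define
\[
 n_e=\pair{\chi_h}{m_h}=\pair{\chi_{h'}}{m_{h'}},\qquad
 a_h=\pair{\chi_h}{p_t}\quad\text{for $h$ at $t$}.
\]
Equation~\eqref{eq:relation} becomes
\begin{equation}\label{eq:expanded}
 \prod_iF_i^{\nu_i}
 =\kappa\prod_eq_e^{n_e}\prod_t\prod_{h\text{ at }t}\chi_h(\lambda_hc_t).
\end{equation}
Each $F_i$ depends on a single factor of $\mathbf S$. By Step~1, each
$F_i^{\nu_i}$ has nonnegative order along \eqref{eq:test}. Comparing the two
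sides of \eqref{eq:expanded} on one factor at a time gives
\begin{equation}\label{eq:ineq}
 n_e\geq0\quad\text{for every }e,\qquad
 \sum_{h\text{ at }t}a_h\geq0\quad\text{for every }t .
\end{equation}

\proofstep{Step 3: the walk}
Suppose that $a_h>0$ for some half-edge $h$. Since $n_e\geq0$,
Lemma~\ref{lem:path}(i) gives $a_{h'}<0$ at the opposite half-edge. By
\eqref{eq:ineq}, a different half-edge $h''$ at the vertex of $h'$ has
$a_{h''}>0$. Repeating this step produces an infinite walk in $\mathsf T$
that never reverses an edge. A finite tree has no such walk.

Hence all $a_h\leq0$, and \eqref{eq:ineq} gives $a_h=0$ for all $h$. If some
$n_e$ were positive, Lemma~\ref{lem:path}(i) would give $a_{h'}<0$. So all
$n_e$ vanish too.

\proofstep{Step 4: the constants}
Lemma~\ref{lem:path}(ii) now applies to every edge and gives
$\chi_h(\lambda_h)\chi_{h'}(\lambda_{h'})=1$. The right side of
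\eqref{eq:expanded} is therefore identically $\kappa$ along
\eqref{eq:test}. The left side tends to $\prod_if_i^{\nu_i}$, so the
relation is satisfied.
\end{proof}

\begin{remark}[Why the base is rational]
The vectors $p_t$ need not be the vertex positions of a tropical map. They
record only the cones in which the components lie. The tree argument
converts this sign information into the exact identities needed for
smoothing. On a graph with a circuit, the walk in Step~3 could close up.
\end{remark}

\section{Pushforward to the main component}

\begin{lemma}[The generic fibre]\label{lem:generic}
The fibre of $\pi$ over a general point of $Z^\circ$ consists of $b!$
points without automorphisms. The curve $T$ is smooth at each of them.
\end{lemma}

\begin{proof}
\proofstep{Step 1: exclude degenerate bases}
Consider twisted stable maps to $BG$ with the monodromies of
Definition~\ref{def:cover}(i) and with $n$ labelled sheets over $y$. Their
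stack has dimension $b-1$, and its boundary has smaller dimension
\cite{ACV}. The boundary therefore does not dominate $\Mbar_{g,1+n}$.

Take a point of $\fP_{\Sigma,N}$ over a general $(C,x_0,\ldots,x_n)$. The
stabilization of $T\to BG$ is smooth. Thus one component $T_0$ has cover
$C$, and all other components map to points of $\Sym^dC$. The map
$T_0\to[\cA^A/G]$ meets the boundary only at the image of $y$, with contact
$\bmu$. Hence $\deg\cE_\rho|_{T_0}=\omega_\rho$ for every $\rho$.

The other components consequently have total degree zero on every
$\cE_\rho$. Some combination of these bundles is ample relative to
$\Sym^dC$, so all those components are constant in the coarse space of
$Y_{\Sigma,N}(C)$. They are contracted when $T\to BG$ is stabilized, so
stability of our map forces $T=T_0$.

\proofstep{Step 2: count the covers}
The cover is a rational function on $C$, up to scale, with polar divisor
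$dx_0$ and zeros at $x_1,\ldots,x_n$. For general $x_0$ we have
$h^0(dx_0)=n+1$ and $h^0((d-1)x_0)=n$. The $n$ general points impose
independent conditions. There is thus exactly one such function up to
scale, and its pole has order exactly $d$.

Its ramification away from $x_0$ has degree $b$. Covers with fewer than $b$
branch values outside $\{0,\infty\}$ depend on fewer than $b-1$ parameters,
so they do not occur for a general marked curve. The fibre over $0$ is
therefore reduced, and there are $b$ distinct simple branch values. These
have $b!$ orderings.

For each ordering, the lift to the blowup is the strict transform. The lift
to the root stack is unique, because the generic point of $T$ avoids the
boundary, and it has the required ages. An automorphism over the given point
of $\fU$ is the identity on $C$, hence on the cover and on these lifts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
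Take $\Sigma$ fine and $N$ as in Lemma~\ref{lem:sections}. The image of
$\pi$ is closed by Lemma~\ref{lem:P}. It lies in $Z$ by
Proposition~\ref{prop:smoothing}, and is dense in $Z$ by
Lemma~\ref{lem:generic}. Hence it equals $Z$.

The class $\pi_*[\fP_{\Sigma,N}]^{\vir}$ is thus pushed forward from
$A_{b-1}(Z)_\bQ=\bQ\cdot[Z]$. Its coefficient can be computed over a dense
open of $Z$. There $\fP_{\Sigma,N}$ is smooth with its fundamental class as
virtual class, by Lemmas~\ref{lem:P} and~\ref{lem:generic}. In
characteristic zero, the degree is the number of points in the general
fibre, namely $b!$.
\end{proof}

\section{Passage from the universal target to $(X,D)$}\label{sec:geometric}

\subsection{The fibre product and its obstruction theory}

\begin{lemma}[Geometric base change]\label{lem:cartesian}
There is a Cartesian square
\[
\begin{tikzcd}
 M_{\Sigma,N}\ar[r,"\phi'"]\ar[d,"\Pi"']&\fP_{\Sigma,N}\ar[d,"\pi"]\\
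 B_\Gamma\ar[r,"\phi"']&\fU .
\end{tikzcd}
\]
With the obstruction theory pulled back from $\phi$, we have
$[M_{\Sigma,N}]^{\vir}=\phi'^{\,!}[\fP_{\Sigma,N}]^{\vir}$.
\end{lemma}

\begin{proof}
\proofstep{Step 1: the fibre categories}
For a map $f:C\to X$ with the induced pairs,
\begin{equation}\label{eq:target-product}
 Y_{\Sigma,N}(C)=[C^d/G]\times_{[X^d/G]}Y_{\Sigma,N}(X).
\end{equation}
Given a family in $M_{\Sigma,N}$, let $C_T\to C\to X$ be the stabilization
of its marked cover. By \eqref{eq:target-product}, the twisted map lifts to
$Y_{\Sigma,N}(C)$, where it remains stable and representable. This gives an
object of the fibre product.

Conversely, an object of the fibre product gives a composite
$T\to Y_{\Sigma,N}(X)$. It is representable because
$[C^d/G]\to[X^d/G]$ is. To check stability, suppose that a component $T_1$
with at most two special points becomes constant. It is not constant in
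$Y_{\Sigma,N}(C)$, so by \eqref{eq:target-product} it is not constant in
$\Sym^dC$. Some component of $C_T$ above $T_1$ therefore survives in $C$ and
is contracted by $f$. That component is a connected cover of $T_1$,
unramified away from the special points. It is rational and has at most two
special points, and the same holds for its image in $C$. This contradicts
the stability of $f$.

Uniqueness of stabilization shows that the two constructions are inverse,
on families and on arrows.

\proofstep{Step 2: the obstruction theories}
The morphism $Y_{\Sigma,N}(X)\to\cY$ is smooth, being a base change of
$[X^d/G]\to[\cA^A/G]$. Consider the tangent triangle of
\[
 Y_{\Sigma,N}(X)\longrightarrow\cY\longrightarrow BG\times\prod_\rho B\bG_m .
\]
It gives a compatible triple of obstruction theories for
$M_{\Sigma,N}\to\fP_{\Sigma,N}\to\mathfrak B$. Here we use that
$\fP_{\Sigma,N}$ is \'etale over $\mathfrak S$, as shown in
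Lemma~\ref{lem:P}. The stack $\mathfrak B$ is smooth over the stack of
twisted curves, so the theory over $\mathfrak B$ defines the usual orbifold
virtual class. Composition of virtual pullbacks
\cite[Theorem~4.8]{Manolache} expresses that class as the pullback of
$[\fP_{\Sigma,N}]^{\vir}$ for the theory given by
$T_{Y_{\Sigma,N}(X)/\cY}$; compare \cite[Section~5.2]{ACW}.

It remains to identify this relative theory. Let $\varpi:\mathcal C\to T$ be
the \'etale twisted cover of degree $d$, and let $\epsilon:\mathcal C\to C$
be coarsening followed by contraction. The bundle $T_{Y_{\Sigma,N}(X)/\cY}$
pulls back to $\varpi_*\epsilon^*f^*T_X(-\log D)$. Since the coarsening is
tame and the contracted curves are rational trees,
$\mathbf R\epsilon_*\cO_{\mathcal C}=\cO_C$. Hence, also in families,
\[
 \mathbf R\Gamma\bigl(T,\varpi_*\epsilon^*f^*T_X(-\log D)\bigr)
 \simeq\mathbf R\Gamma\bigl(C,f^*T_X(-\log D)\bigr).
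\]
Over a square-zero extension with a fixed lift to $\fP_{\Sigma,N}$, the
torsor of local lifts of $T\to Y_{\Sigma,N}(X)$ is obtained from the torsor
of local lifts of $f$ by $\varpi_*\epsilon^*$. The displayed isomorphism
therefore matches obstruction classes and torsors of liftings. So the
relative theory is the pullback of that of $\phi$, as in
\cite{Costello,AW}.
\end{proof}

\subsection{The final comparison}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply in turn Lemma~\ref{lem:cartesian}, formula~\eqref{eq:push-pull},
Theorem~\ref{thm:universal}, and Lemma~\ref{lem:log}:
\[
\begin{aligned}
 \Pi_*[M_{\Sigma,N}]^{\vir}
 &=\Pi_*\phi'^{\,!}[\fP_{\Sigma,N}]^{\vir}
  =\phi^!\pi_*[\fP_{\Sigma,N}]^{\vir}\\
 &=b!\,\phi^![Z]
  =b!\,\varrho_*[\Log_\Gamma(X\mid D)]^{\vir}.
\end{aligned}
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:numbers}]
The monodromies and ages in Definition~\ref{def:cover} select open and
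closed substacks $J_y$, $J_\infty$, and $J_{(2)}$ of the rigidified inertia
stack of $Y_{\Sigma,N}(X)$. The class $\mathbf 1_{(2)}$ is the unit of
$J_{(2)}$. The sector $J_\infty$ maps to the small diagonal $X$, and
$\widetilde\gamma_0$ is the pullback of $\gamma_0$.

The labellings of sheets form a finite \'etale cover $J'_y\to J_y$, and
$J'_y$ maps to $\Ev$. Define $\widetilde\gamma$ by pulling $\gamma$ back to
$J'_y$ and pushing it forward to $J_y$. The stack $M_{\Sigma,N}$ is the base
change along $J'_y\to J_y$ of the stack of twisted stable maps with these
sectors and degrees. Cap \eqref{eq:main} with
$\ev^*\gamma\cdot\ev_0^*\gamma_0$ and apply the projection formula.
\end{proof}

\end{document}
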